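\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,changepage}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\VecD}{\mathrm{Vec}^{\Delta}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sh}{Sh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Noetherianity and structure of $\Delta$-varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $\Delta$-variety is a Zariski closed class of tensors, of all orders and dimensions, that is stable under linear maps and flattenings. We prove two theorems about arbitrary $\Delta$-varieties, in every characteristic. The first says that each one is cut out set-theoretically by finitely many equations, and that membership can be tested on contractions to a bounded number of factors. In particular, $\Delta$-varieties satisfy the descending chain condition. The second says that, over an algebraically closed field, a $\Delta$-variety either contains all tensors or lies in a secant variety of an osculating variety of the Segre.

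The first theorem removes the bound on rank from a theorem of Draisma and Kuttler, and the bound on order from the tensor case of Draisma's noetherianity theorem. As applications, we obtain bounded degree equations for secant varieties of osculating varieties, and we show that the dimension of a proper $\Delta$-variety grows at most polynomially in the number of factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an infinite field $\bk$. A {\bf tensor} of order $n \ge 1$ is a linear form on $V_1 \otimes \cdots \otimes V_n$, where the $V_i$ are finite-dimensional vector spaces. One can {\bf restrict} a tensor along linear maps $U_i \to V_i$, and one can {\bf flatten} it by partitioning the factors into groups and treating each group as a single factor. The tensors obtained in this way are its {\bf minors}. They include its {\bf contractions}, in which fixed vectors are inserted in some of the factors. A {\bf $\Delta$-variety}, in the sense of Snowden \cite{delta}, is a class of tensors that is closed under minors and is Zariski closed in each space $(V_1 \otimes \cdots \otimes V_n)^*$. It is {\bf proper} if it omits some tensor. Here are some examples:
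\begin{itemize}
\item The cones over the Segre varieties, and over their $r$th secant varieties.

\item Given linear forms $\lambda_i \in V_i^*$, put
\[
O_k(\lambda)=\sum_{\# S \le k} \Big( \bigotimes_{i \in S} V_i^* \Big) \otimes \bigotimes_{i \notin S} \lambda_i .
\]
When the $\lambda_i$ are non-zero, this is the $k$th {\bf osculating space} of the Segre at $\lambda_1 \otimes \cdots \otimes \lambda_n$. It then consists of the tensors that vanish whenever more than $k$ of the arguments $v_i$ satisfy $\lambda_i(v_i)=0$. Let $X_{r,k}$ be the closure of the set of sums of $r$ tensors, each lying in some $O_k(\lambda)$. Then $X_{r,0}$ is the secant variety, and $X_{1,1}$ is the tangential variety. For $k \ge 2$, the matrices in $X_{r,k}$ have unbounded rank.

\item Given any closed condition on tensors of order $d$, such as a bound on slice rank, the tensors all of whose minors of order $d$ satisfy the condition.
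\end{itemize}

The theory of $\Delta$-modules was created to study the equations and syzygies of such varieties. Sam and Snowden \cite[\S 9]{grobner} proved that finitely generated $\Delta$-modules are noetherian over every field. It follows that the equations of a $\Delta$-variety \emph{of any one degree} admit a finite description. As they point out there, this leaves open whether finitely many degrees suffice. We are thus led to:
\vskip .5\baselineskip
\begin{adjustwidth}{.55in}{.55in}
{\bf Main Problem.} Decide whether every $\Delta$-variety is defined by finitely many equations, and describe the tensors that a proper $\Delta$-variety can contain.
\end{adjustwidth}
\vskip .5\baselineskip
We solve this problem at the level of sets. We do not prove that the equations generate the ideal, and our bounds are not effective; see \S\ref{s:problems}.

\subsection{Noetherianity}

Our first theorem says that every $\Delta$-variety is defined by a local condition.

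\begin{theorem} \label{thm:A}
Let $X$ be a $\Delta$-variety. There is an integer $s$ with the following property. A tensor $T$ belongs to $X$ if and only if, for every contraction of $T$ to at most $s$ factors, all restrictions of that contraction to $(\bk^s, \ldots, \bk^s)$ belong to $X$.
\end{theorem}

\begin{corollary} \label{cor:A}
Every $\Delta$-variety is the zero set of the pullbacks of finitely many polynomials. In particular, it is defined in a degree that does not depend on the number of factors or on their dimensions. Every descending chain of $\Delta$-varieties stabilizes.
\end{corollary}

\subsection{Structure}

Our second theorem says that the varieties $X_{r,k}$ are cofinal among the proper $\Delta$-varieties.

\begin{theorem} \label{thm:B}
Suppose $\bk$ is algebraically closed, and let $X$ be a proper $\Delta$-variety. There are integers $r$ and $k$ such that every tensor in $X$ is a sum of at most $r$ tensors, each lying in some $O_k(\lambda)$. In particular, $X \subset X_{r,k}$. Conversely, each $X_{r,k}$ is a proper $\Delta$-variety.
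\end{theorem}

Thus a single non-trivial equation, imposed on all minors of a tensor, forces a decomposition whose size is independent of the order of the tensor. The two theorems are analogous to the finite basis theorem and the structure theorem in the theory of graph minors.

\subsection{Applications}

We record three consequences. The proofs are in \S\ref{s:noeth} and \S\ref{ss:structure}.

\subsubsection{Osculating varieties}
By Corollary~\ref{cor:A}, the $r$th secant variety of the $k$th osculating variety of a Segre variety is defined set-theoretically in a degree depending only on $r$, $k$ and $\bk$.

\subsubsection{Testing membership}
A tensor of order $n$ can have exponentially many entries. Nevertheless, membership in a fixed $\Delta$-variety is decided by $O(n^s)$ values of the tensor on suitably general product vectors, whatever the dimensions of the factors.

\subsubsection{A gap in dimension}
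Let $X$ be a proper $\Delta$-variety over an algebraically closed field. There are constants $C$ and $k$ such that the part of $X$ in $((\bk^v)^{\otimes n})^*$ has dimension at most $C(nv)^k$, for all $n, v \ge 1$. The ambient space has dimension $v^n$.

\subsection{Relation to previous work}

\begin{itemize}
\item Draisma and Kuttler \cite{dk} proved that tensors of bounded border rank are defined set-theoretically in bounded degree. Their method applies to $\Delta$-varieties in which the matrices have bounded rank. To our knowledge, no general result was available without that hypothesis. Explicit equations for $X_{2,0}$ and $X_{1,1}$ in characteristic $0$ are given in \cite{raicu, or}.

\item Draisma \cite{draisma} proved that polynomial functors are topologically noetherian, which treats tensors of any one order. The proof of noetherianity in \S\ref{s:offdiag} follows his method of shifting and eliminating a top variable. A different extension of his theorem, to powers of $\mathbf{GL}$-varieties, appears in \cite{cddef}.

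\item Bik, Draisma and Eggermont \cite{bde} proved that a proper closed class of tensors of one order has bounded partition rank. Theorem~\ref{thm:B} is a counterpart for unbounded order. We use their result, and recall the proof, in Lemma~\ref{lem:multilinear}.

\item Draisma and Kuttler use determinants to express all entries of a tensor in terms of a few of them. We do the same in \S\ref{s:charts} with an arbitrary equation, by differentiating with respect to the contraction vectors. This step and the cloning argument behind Theorem~\ref{thm:B} are the main new ingredients.
\end{itemize}

\subsection{Guide to the paper}

The first part (\S\ref{s:offdiag}) concerns an auxiliary category and its off-diagonal tensors. We prove a noetherianity theorem and a cloning theorem for them by a single induction.

The second part applies these results. In \S\ref{s:charts} we cover a proper $\Delta$-variety by finitely many kinds of charts, and embed each chart in a space of off-diagonal tensors. We prove Theorem~\ref{thm:A} in \S\ref{s:noeth} and Theorem~\ref{thm:B} in \S\ref{s:structure}. In \S\ref{s:example} we show that the descending chain condition fails for more general ambient spaces, and in \S\ref{s:problems} we list some questions.

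\subsection{Notation}

\begin{itemize}
\item We put $[n]=\{1,\ldots,n\}$, and write $e_1, \ldots, e_n$ for the standard basis of $\bk^n$.
\item Closed sets and closures refer to the Zariski topology on $\bk$-points.
\item As in \cite{grobner}, $\VecD$ is the category of finite families of finite-dimensional vector spaces; we take the families to be non-empty. A morphism $\{U_i\}_{i \in I} \to \{V_j\}_{j \in J}$ is a surjection $f \colon J \to I$ together with linear maps $U_i \to \bigotimes_{f(j)=i} V_j$. Minors are pullbacks along these morphisms. For a $\Delta$-variety $X$, we write $X(\{V_i\})$ for its part in $(\bigotimes V_i)^*$.
\end{itemize}

\part{Theory}

\section{Off-diagonal tensors} \label{s:offdiag}

In this section we study tensors that involve a bounded number of factors, chosen from an unbounded supply. The main result is stated in \S\ref{ss:defs}. We prove some lemmas in \S\ref{ss:lemmas} and \S\ref{ss:shift}, and carry out the induction in \S\ref{ss:induction}.

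\subsection{Definitions and statement of results} \label{ss:defs}

Let $m \ge 0$, and define a category $\cP_m$ as follows. An object $V$ consists of a finite set $J=J(V)$ of {\bf sites} and a finite-dimensional vector space $V_i$ for each $i \in [m] \amalg J$. We call the indices in $[m]$ {\bf marked}. A morphism $\varphi \colon U \to V$ consists of
\begin{itemize}
\item linear maps $U_i \to V_i$ for $i \in [m]$;
\item pairwise disjoint non-empty subsets $J_k \subset J(V)$ for $k \in J(U)$; and
\item linear maps $U_k \to \bigoplus_{l \in J_k} V_l$ for $k \in J(U)$.
\end{itemize}
The {\bf size} of $\varphi$ is $\sum_k \# J_k$. For $J' \subset J(V)$, let $V|_{J'}$ be the object obtained by discarding the other sites. It has an evident morphism to $V$.

For $A \subset [m]$ and $s \ge 0$, put
\[
E_{A,s}(V)=\bigoplus_{S \subset J,\ \# S=s} \ \bigotimes_{i \in A \amalg S} V_i .
\]
Since the sets $J_k$ are disjoint, this is a functor on $\cP_m$. Its {\bf type} is the pair $(s, \# A)$, and we order types lexicographically. A {\bf tensor functor} is a finite direct sum of functors $E_{A,s}$. We compare two tensor functors, possibly for different $m$, by the multiplicity of the largest type at which their multiplicities differ. This order has no infinite descending chains.

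Let $E$ be a tensor functor. A {\bf subvariety} $Y$ of $E^*$ is a choice of closed subsets $Y(V) \subset E(V)^*$ such that $\varphi^* Y(V) \subset Y(U)$ for all $\varphi \colon U \to V$. For example, a polynomial $f$ on $E(U)^*$ defines a subvariety $Z(f)$, whose points in $E(V)^*$ are those $y$ with $f(\varphi^* y)=0$ for all $\varphi \colon U \to V$.

Given $M \subset J(V)$ and $n \ge 1$, let $V^{M,n}$ be the object obtained by replacing each site $k \notin M$ with $n$ sites $(k,1), \ldots, (k,n)$, each carrying $V_k$. These are the {\bf clones} of $k$. A choice of an injection $[n] \to [n']$ for each $k \notin M$ gives a morphism $V^{M,n} \to V^{M,n'}$.

\begin{definition}
A point $y \in Y(V)$ is {\bf clonable outside $M$} if there are points $y_n \in Y(V^{M,n})$, with $y_1=y$, such that $y_{n'}$ pulls back to $y_n$ under all of these morphisms.
\end{definition}

\begin{theorem} \label{thm:offdiag}
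Let $E$ be a tensor functor and let $Y$ be a subvariety of $E^*$.
\begin{enumerate}
\item[(a)] Every descending chain of subvarieties of $Y$ stabilizes.
\item[(b)] If $\bk$ is algebraically closed, there is an integer $c$ such that every point of $Y$ is clonable outside a set of at most $c$ sites.
\end{enumerate}
\end{theorem}

\subsection{Two lemmas} \label{ss:lemmas}

\begin{lemma} \label{lem:witness}
Let $f$ be a polynomial on $E(U)^*$. There is an integer $c$ such that for every $y \in E(V)^*$ outside $Z(f)$ we have $f(\varphi^* y) \ne 0$ for some $\varphi \colon U \to V$ of size at most $c$.
\end{lemma}

\begin{proof}
Let $e$ be the largest $s$ for which some $E_{A,s}$ occurs in $E$. Choose any $\varphi$ with $f(\varphi^* y) \ne 0$, and let $\varphi_t$ be obtained by multiplying its component in $V_l$ by $t_l$, for each site $l$. Then $f(\varphi_t^* y)$ is a non-zero polynomial in $t$ of degree at most $e \deg f$. Since $\bk$ is infinite, it is non-zero at a point $t$ with at most $e \deg f$ non-zero coordinates. Remove from each $J_k$ the sites with $t_l=0$, keeping one if none would remain. The resulting morphism has size at most $e \deg f+\# J(U)$.
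\end{proof}

\begin{lemma} \label{lem:graph}
Let $H$ and $R$ be finite-dimensional vector spaces, let $\pi \colon H^* \times R^* \to H^*$ be the projection, and let $h$ be a polynomial on $H^*$. Let $q$ be $1$ or a power of the characteristic. Suppose $\Gamma \subset H^* \times R^*$ is defined by $h \ne 0$ and by one equation $z^q=g_z$, with $g_z \in \Sym(H)[1/h]$, for each $z$ in a basis of $R$. Let $C$ be closed in $\Gamma$ and let $D$ be the closure of $\pi(C)$. Then $C=\Gamma \cap \pi^{-1}(D)$. If $\bk$ is algebraically closed, then $\pi$ maps $C$ bijectively onto $D \cap \{h \ne 0\}$.
\end{lemma}

\begin{proof}
Let $G$ be a polynomial vanishing on $C$. The variables $z$ enter $G^q$ only through their $q$th powers. Thus $h^e G^q=G' \circ \pi$ on $\Gamma$, for some $e$ and some polynomial $G'$ on $H^*$. As $G'$ vanishes on $D$, we see that $G$ vanishes on $\Gamma \cap \pi^{-1}(D)$. This proves the first statement. The second follows, since $\pi \colon \Gamma \to \{h \ne 0\}$ is bijective when $\bk$ is algebraically closed.
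\end{proof}

\subsection{Shifts and elimination} \label{ss:shift}

Fix an object $U$ of $\cP_m$ and a family $\tau=(M_k)_{k \in J(U)}$ of disjoint non-empty finite sets. Let $M$ be their union and put $m'=m+\# M$. We identify the marked indices of $\cP_{m'}$ with $[m] \amalg M$. Define the {\bf shift} $\Sh_\tau \colon \cP_{m'} \to \cP_m$ as follows. The object $\Sh_\tau V$ has sites $M \amalg J(V)$, and its spaces are
\[
U_i \oplus V_i \quad (i \in [m]), \qquad U_k \oplus V_l \quad (l \in M_k), \qquad V_l \quad (l \in J(V)).
\]
There is a natural morphism $\iota \colon U \to \Sh_\tau V$. It is the inclusion on marked indices, and the diagonal map $U_k \to \bigoplus_{l \in M_k} U_k$ on sites.

Expanding the tensor products shows that $E_{A,s} \circ \Sh_\tau$ is the direct sum of $E_{A,s}$ and of functors of smaller type. Indeed, a summand that uses a site in $M$ has a smaller value of $s$. A summand that uses no such site, but uses some $U_i$, has the same $s$ and a smaller set $A$.

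Now write $E=E' \oplus R$, where $R=E_{A,s}$ is a summand of maximal type, and assume that this type is not $(0,0)$. By the previous paragraph,
\[
E \circ \Sh_\tau=H \oplus R,
\]
where $H$ is a tensor functor on $\cP_{m'}$ that is smaller than $E$. Let $\pi$ be the projection onto $H^*$.

Choose bases of the spaces in $U$, and let $x=(x_\alpha)$ be the resulting basis of $R(U)$. Let $F$ be a polynomial on $E(U)^*$ of the form $\widetilde{F}(x^q)$, where $\widetilde{F}$ has coefficients in $\Sym(E'(U))$ and $q$ is $1$ or a power of the characteristic. Fix an index $\alpha$ and put
\begin{equation} \label{eq:h}
h=(\partial \widetilde{F}/\partial x_\alpha)(x^q).
\end{equation}
The function $h_\tau(y)=h(\iota^* y)$ on $E(\Sh_\tau V)^*$ involves only the constant summands of $H$. In particular, it is unchanged by pullback along morphisms of $\cP_{m'}$.

\begin{lemma} \label{lem:elim}
Let $V$ be an object of $\cP_{m'}$ and let $z \in R(V)$ be a pure tensor in one of the summands. There is a polynomial $g$ on $H(V)^*$ such that $h_\tau z^q=g$ on $Z(F)(\Sh_\tau V)$.
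\end{lemma}

\begin{proof}
Write $x_\alpha=\bigotimes_{i \in B} u_i$, where $B=A \amalg S$ for some $S \subset J(U)$ and the $u_i$ are basis vectors. The set $B$ is non-empty. Match $S$ with the $s$ sites used by $z$, and write $z=\bigotimes_{i \in B} z_i$ accordingly. For scalars $t=(t_i)_{i \in B}$, define $\iota_t \colon U \to \Sh_\tau V$ to send $u_i$ to $\iota(u_i)+t_i z_i$ for $i \in B$, and to agree with $\iota$ on the other basis vectors. This is a morphism, once we add the site of $z_k$ to $M_k$ for each $k \in S$.

Consider the image under $\iota_t$ of a basis tensor of $E(U)$, as a polynomial in $t$. All of its coefficients lie in $H(V)$, with one exception: the coefficient of $\prod_{i \in B} t_i$ in the image of $x_\alpha$ is $z$. Therefore the coefficient of $\prod_{i \in B} t_i^q$ in $F(\iota_t^* y)$ is $h_\tau(y) z(y)^q$ plus a polynomial in $\pi(y)$. This coefficient vanishes when $y$ belongs to $Z(F)$.
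\end{proof}

\subsection{Proof of Theorem~\ref{thm:offdiag}} \label{ss:induction}

We use induction on $E$, for all $m$ at once.

Suppose first that all summands have type $(0,0)$, so that $E$ is constant. A morphism $U \to V$ exists exactly when $\# J(U) \le \# J(V)$. Thus a subvariety is a descending sequence of closed sets $Y(n) \subset E^*$, where $n$ is the number of sites. Their vanishing ideals $I_n$ form an ideal $\bigoplus I_n t^n$ of the noetherian ring $\Sym(E)[t]$, which gives (a). For (b), choose $c$ such that $Y(n)$ is constant for $n \ge c$. Take $M=J$ if $\# J \le c$, and $M=\emptyset$ otherwise.

In the remaining case, write $E=E' \oplus R$ as in \S\ref{ss:shift}. For a subvariety $Y$ of $E^*$, let $Y'$ be the objectwise closure of its image in $(E')^*$. A polynomial on some $E(U)^*$ is a {\bf vertical equation} for $Y$ if it vanishes on $Y(U)$ but not on $Y'(U) \times R(U)^*$. Let $\delta(Y)$ be the least degree in the variables $x$ of a vertical equation. Then $\delta(Y) \ge 1$, and we put $\delta(Y)=\infty$ if there is no vertical equation, that is, if $Y=Y' \times R^*$. Since the theorem holds for $E'$, the pairs $(Y', \delta(Y))$ have no infinite descending chain in the lexicographic order. We argue by a second induction on this pair.

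\vskip .3\baselineskip
\noindent \textit{Case 1: $\delta(Y)=\infty$.} Every subvariety strictly contained in $Y$ has a smaller pair, so (a) holds. For (b), let $(y',w)$ be a point of $Y(V)$, and let $(y'_n)$ be clones of $y'$ outside a bounded set $M$. Define $\mu_n \colon R(V^{M,n}) \to R(V)$ on the summand indexed by a set of sites as follows. It is the evident identification if no two of the sites are clones of each other, and it is zero otherwise. Then the points $(y'_n, w \circ \mu_n)$ are clones of $(y',w)$.

\vskip .3\baselineskip
\noindent \textit{Case 2: $\delta(Y)<\infty$.} Choose a vertical equation $F$ on $E(U)^*$ of degree $\delta(Y)$ in $x$. Regard it as a polynomial in $x$, and discard the terms whose coefficients vanish on $Y'(U)$. Write $F=\widetilde{F}(x^q)$, where $q=1$ in characteristic $0$, and $q$ is the largest possible power of the characteristic otherwise. Some partial derivative of $\widetilde{F}$ is non-zero; use it to define $h$ by \eqref{eq:h}. Then $h$ does not vanish on $Y'(U) \times R(U)^*$, and its degree in $x$ is less than $\delta(Y)$. Put $Y_0=Y \cap Z(h)$. Either $Y_0' \ne Y'$, or $h$ is a vertical equation for $Y_0$. In both cases the theorem holds for $Y_0$ by induction.

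Let $y \in Y(V)$ be a point outside $Y_0$. By Lemma~\ref{lem:witness}, there is a morphism $\varphi \colon U \to V$ of bounded size with $h(\varphi^* y) \ne 0$. Let $\tau=(J_k)$ be its family of subsets; up to relabeling, only finitely many $\tau$ occur. Let $V^+$ be the object of $\cP_{m'}$ obtained from $V$ by marking the sites in $\bigcup J_k$. The components of $\varphi$ and the identity maps define a morphism $\psi \colon \Sh_\tau V^+ \to V$ with $\psi \iota=\varphi$. The inclusion $V \to \Sh_\tau V^+$ is a section of $\psi$. Thus $y$ and $y^+=\psi^* y$ are pullbacks of each other, so they belong to the same subvarieties. Moreover, $h_\tau(y^+) \ne 0$.

For a subvariety $Y_1 \subset Y$, let $C_\tau(Y_1)$ be the locus $h_\tau \ne 0$ in $Y_1 \circ \Sh_\tau$. Let $D_\tau(Y_1)$ be the objectwise closure of its image under $\pi$, which is a subvariety of $H^*$. By Lemmas~\ref{lem:elim} and~\ref{lem:graph}, $D_\tau(Y_1)$ determines $C_\tau(Y_1)$. By the previous paragraph, $Y_1$ is therefore determined by $Y_1 \cap Y_0$ and the finitely many $D_\tau(Y_1)$. The theorem holds for $Y_0$ and for each $H$, so (a) follows.

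For (b), it suffices to treat the points $y$ outside $Y_0$. By induction, $\pi(y^+)$ has clones in $D_\tau(Y)$ outside a bounded set of sites. The function $h_\tau$ has the same non-zero value on all of these clones. By Lemma~\ref{lem:graph}, they lift uniquely to $C_\tau(Y)$, and uniqueness shows that the lifts are compatible under pullback. Pulling them back along the inclusions gives clones of $y$, outside the union of that set and $\bigcup J_k$. \qed

\begin{corollary} \label{cor:local}
Every subvariety $Y$ of $E^*$ is a finite intersection of subvarieties $Z(f)$. Furthermore, there is an integer $c$ such that a point $y \in E(V)^*$ belongs to $Y$ if its pullback to $V|_{J'}$ belongs to $Y$ whenever $\# J' \le c$.
\end{corollary}

\begin{proof}
The first statement follows from Theorem~\ref{thm:offdiag}(a), applied to $E^*$. The second then follows from Lemma~\ref{lem:witness}.
\end{proof}

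\part{Applications}

\section{Charts on a $\Delta$-variety} \label{s:charts}

Throughout this section, $X$ is a proper $\Delta$-variety. In \S\ref{ss:multilinear} we find a multilinear equation for $X$. In \S\ref{ss:truncation} we use it to recover a tensor in $X$ from its entries that involve a bounded number of sites.

\subsection{Multilinear equations} \label{ss:multilinear}

If $X$ omits a tensor of order $1$, then it omits one of order $2$, obtained by adding a one-dimensional factor. We can thus fix $d \ge 2$ such that $X$ omits a tensor of order $d$.

\begin{lemma} \label{lem:multilinear}
For some $N \ge 1$, there is a non-zero polynomial
\[
F(T)=\sum_{\sigma_2, \ldots, \sigma_d \in S_N} c_\sigma \prod_{a=1}^N T(e_a, e_{\sigma_2(a)}, \ldots, e_{\sigma_d(a)})
\]
that vanishes on the tensors of order $d$ in $X(\bk^N, \ldots, \bk^N)$.
\end{lemma}

\begin{proof}
We may assume that $X$ contains tensors of order $d$. We first show, following \cite{bde}, that they have bounded partition rank over $\overline{\bk}$. This means that each is a sum of a bounded number of products $T' \otimes T''$, where $T'$ and $T''$ are tensors on complementary non-empty sets of factors.

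Consider the non-zero equations of $X$ in order $d$ that are homogeneous in each basis vector of each factor. Among those of some fixed degree, choose one, $G$, that involves as many basis vectors as possible. Suppose $G$ has degree $q>0$ in the basis vector $u$, and substitute $u+tu'$ for $u$, where $u'$ is a new basis vector. For $0<i<q$, the coefficient of $t^i$ is an equation involving more basis vectors, so it is zero. Thus $G$ is additive in the coordinates that involve $u$. It follows that $q$ is $1$ or a power of the characteristic, and that each monomial of $G$ contains just one such coordinate, raised to the power $q$.

Number the bases so that a monomial $\prod_{a=1}^n T(e_a, \ldots, e_a)^{q_a}$ occurs in $G$. Put $G_n=G$, and let $G_{j-1}$ be the coefficient of $T(e_j, \ldots, e_j)^{q_j}$ in $G_j$. Then $G_0$ is a non-zero constant. Given $T \in X$ of order $d$, let $j \ge 1$ be minimal such that $G_j$ vanishes on all restrictions of $T$. Choose $j-1$ vectors in each factor on which $G_{j-1}$ is non-zero, and let the $j$th vectors $v_1, \ldots, v_d$ vary. The equation $G_j=0$ expresses $T(v_1, \ldots, v_d)^{q_j}$ as a linear combination of $q_j$th powers of products. In each product, the $v_i$ are distributed over at least two values of $T$. Taking $q_j$th roots shows that the partition rank of $T$ over $\overline{\bk}$ is at most the number of monomials in $G$.

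Hence there is a fixed list of $\rho$ bipartitions of $[d]$ such that every such $T$ has the form $\sum_{i=1}^\rho T_i' \otimes T_i''$ over $\overline{\bk}$. Substitute this expression, with indeterminate entries, into the $(N!)^{d-1}$ monomials in the statement. Each resulting monomial in the entries of the $T_i'$ and $T_i''$ uses each of the $dN$ basis vectors once. There are at most $\rho^{dN}$ ways to assign the basis vectors to the $\rho$ terms. If the $i$th term receives $N_i$ vectors from each factor, it contributes $(N_i!)^{d-2}$ monomials. So at most $\rho^{dN} (N!)^{d-2}$ monomials occur in all. When $N!>\rho^{dN}$, we obtain a linear dependence over the prime field, which is the required $F$.
\end{proof}

Fix such an $F$. After permuting the bases, we may assume that the coefficient indexed by the identity permutations is non-zero. For $0 \le j \le N$, put
\[
F_j(T)=\sum_{\sigma_2, \ldots, \sigma_d \in S_j} c_\sigma \prod_{a=1}^j T(e_a, e_{\sigma_2(a)}, \ldots, e_{\sigma_d(a)}),
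\]
where $S_j \subset S_N$ in the usual way. Then $F_N=F$, and $F_0$ is a non-zero constant. For $j \ge 1$,
\begin{equation} \label{eq:Fj}
F_j(T)=F_{j-1}(T) \, T(e_j, \ldots, e_j)+\cdots,
\end{equation}
where in each omitted monomial the $d$ vectors $e_j$ are distributed over at least two values of $T$.

Let $T$ be a tensor on $\{V_i\}_{i \in I}$. An {\bf instance} of $F_j$ on $T$ is a scalar obtained as follows. Choose disjoint non-empty subsets $A_1, \ldots, A_d$ of $I$. Contract $T$ with vectors in the remaining factors, and flatten the result to order $d$. Then evaluate $F_j$ on vectors $y_{g,1}, \ldots, y_{g,j} \in \bigotimes_{i \in A_g} V_i$, for $g \in [d]$. The {\bf size} of the instance is $\sum \# A_g$. An instance is linear in each $y_{g,a}$.

\subsection{Truncation} \label{ss:truncation}

A {\bf chart} $\gamma$ consists of an integer $j \in [N]$, an integer $m \le dj$, and a partition of $[m]$ into non-empty sets $A_1, \ldots, A_d$. There are finitely many charts. Fix one. For an object $V$ of $\cP_m$, let $\Phi V$ be the family of spaces
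\[
\bk^{j-1} \oplus V_i \quad (i \in [m]), \qquad \bk \oplus V_k \quad (k \in J(V)).
\]
Write $1$ for the distinguished vector of $\bk \oplus V_k$. The tensor product of this family decomposes as $\bigoplus_{s \ge 0} E^{(s)}(V)$. Here $E^{(s)}$ is a sum of functors $E_{A,s}$, and is spanned by the pure tensors having a vector of $V_k$ at exactly $s$ sites and $1$ at the others. Given a tensor $T$ on $\Phi V$, we write $T(v;w_S)$ for its value on such a pure tensor. In this notation, $v \in \bigotimes_{i \in [m]} (\bk^{j-1} \oplus V_i)$, and $w_S=(w_k)_{k \in S}$ with $w_k \in V_k$.

A morphism $\varphi \colon U \to V$ in $\cP_m$ acts on these tensor products, and its action is induced by a morphism $\Phi U \to \Phi V$ in $\VecD$. To see this, map $\bk \oplus U_k$ to $\bigotimes_{l \in J_k} (\bk \oplus V_l)$ by
\[
1 \mapsto 1 \otimes \cdots \otimes 1, \qquad w \mapsto \sum_{l \in J_k} 1 \otimes \cdots \otimes \varphi_l(w) \otimes \cdots \otimes 1,
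\]
where the $\varphi_l$ are the components of $\varphi$. Attach the sites lying in no $J_k$ to the first marked index, using the vector $1$. Consequently, the sets $X(\Phi V)$ are stable under pullback in $\cP_m$.

Put $E_\gamma=\bigoplus_{s<d} E^{(s)}$, and let $\pi(T) \in E_\gamma(V)^*$ be the truncation of $T$. For $a<j$, put $y_{g,a}=\bigotimes_{i \in A_g} e_a$. Let $h(T)$ be the instance of $F_{j-1}$ that uses these vectors and contracts every site with $1$. This is a polynomial in $\pi(T)$, and it is unchanged by pullback in $\cP_m$.

We now define equations on the tensors on $\Phi V$. Choose the following data:
\begin{itemize}
\item a subset $S \subset J(V)$ and distinct elements $k_1, \ldots, k_d$ of $S$;
\item vectors $w_k \in V_k$ for $k \in S$; and
\item vectors $v_g \in \bigotimes_{i \in A_g} (\bk^{j-1} \oplus V_i)$ for $g \in [d]$.
\end{itemize}
Put $v=v_1 \otimes \cdots \otimes v_d$ and $S'=S \setminus \{k_1, \ldots, k_d\}$. Consider the instance of $F_j$ with groups $A_g \cup \{k_g\}$ and with vectors
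\[
y_{g,1} \otimes 1, \quad \ldots, \quad y_{g,j-1} \otimes 1, \quad v_g \otimes w_{k_g},
\]
in which each site $k \in S'$ is contracted with $1+t_k w_k$, and each site outside $S$ with $1$. This instance has size $m+d$, however large $S$ is. It is a polynomial in the $t_k$. Let $Q(T)$ be the coefficient of $\prod_{k \in S'} t_k$.

Each monomial of $Q(T)$ is a product of $j$ values $T(-;w_{S_b})$, where $S$ is the disjoint union of $S_1, \ldots, S_j$. If some $S_b$ is all of $S$, then that value contains all $d$ of the vectors $v_g$. Thus \eqref{eq:Fj} gives
\begin{equation} \label{eq:Q}
Q(T)=h(T) \, T(v;w_S)+\big(\text{a polynomial in the values $T(-;w_{S''})$ with $S'' \subsetneq S$}\big).
\end{equation}
Let $\Omega_\gamma(V)$ be the set of tensors $T$ on $\Phi V$ such that $h(T) \ne 0$ and $Q(T)=0$ for all choices of the data.

\begin{proposition} \label{prop:chart}
The sets $\Omega_\gamma(V)$ are stable under pullback in $\cP_m$. There is a subvariety $Y_\gamma$ of $E_\gamma^*$ such that a tensor $T \in \Omega_\gamma(V)$ belongs to $X$ if and only if $\pi(T)$ belongs to $Y_\gamma$. If $\bk$ is algebraically closed, then $\pi$ maps $X(\Phi V) \cap \Omega_\gamma(V)$ bijectively onto $Y_\gamma(V) \cap \{h \ne 0\}$.
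\end{proposition}

\begin{proof}
Each monomial of $Q$ uses each $w_k$ exactly once. A morphism $\varphi$ fixes the $y_{g,a}$ and replaces $w_k$ with $\sum_{l \in J_k} \varphi_l(w_k)$. Therefore $Q(\varphi^* T)$ is a sum, over the choices of one site $l \in J_k$ for each $k \in S$, of expressions of the same kind as $Q(T)$. This proves the first statement.

Let $Y_\gamma(V)$ be the closure of $\pi(X(\Phi V) \cap \Omega_\gamma(V))$. These sets form a subvariety. By \eqref{eq:Q} and induction on $\# S$, every coordinate $T(v;w_S)$ agrees on $\Omega_\gamma(V)$ with a polynomial in $\pi(T)$ and $1/h(T)$. The remaining statements now follow from Lemma~\ref{lem:graph}, with $q=1$.
\end{proof}

The charts cover $X$. In fact, they cover all tensors whose small contractions lie in $X$:

\begin{proposition} \label{prop:cover}
Let $T$ be a non-zero tensor of order at least $d$, all of whose contractions to at most $d(N+1)$ factors belong to $X$. Then there are a chart $\gamma$, an object $V$ and a tensor $T^+ \in \Omega_\gamma(V)$ such that, after relabeling the factors, $T$ and $T^+$ are restrictions of each other.
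\end{proposition}

\begin{proof}
Let $j$ be minimal such that all instances of $F_j$ on $T$ of size at most $d(j+1)$ vanish. The hypothesis shows that $j$ exists, and $j \ge 1$ since $F_0 \ne 0$. Thus $F_{j-1}$ has a non-zero instance of size $m \le dj$. Its groups $A_1, \ldots, A_d$ define a chart $\gamma$.

By linearity, we may assume that the vectors in this instance are pure tensors $\bigotimes_{i \in A_g} u_{i,a}$. The contraction vectors are non-zero if $j>1$, and we may choose them to be non-zero if $j=1$. Write each contracted factor as $\bk \oplus V_k$, with the contraction vector as $1$. Let $V_i$ be the $i$th factor of $T$ for $i \in [m]$, and map $\bk^{j-1} \oplus V_i$ to $V_i$ by $e_a \mapsto u_{i,a}$ and the identity. Let $T^+$ be the restriction of $T$ along these maps. They are split, so $T$ is also a restriction of $T^+$.

By construction, $h(T^+) \ne 0$. Every instance of $F_j$ on $T^+$ of size $m+d \le d(j+1)$ is an instance on $T$, and so vanishes. Since $\bk$ is infinite, all $Q(T^+)$ vanish.
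\end{proof}

\section{Noetherianity} \label{s:noeth}

In this section we prove Theorem~\ref{thm:A} and its consequences. The point is that Proposition~\ref{prop:cover} requires only the small contractions of a tensor to lie in $X$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The condition is necessary, and there is nothing to prove unless $X$ is proper. We first find $s_0$ such that $T \in X$ whenever all contractions of $T$ to at most $s_0$ factors belong to $X$.

Choose $s_0 \ge d(N+1)$ so that $s_0 \ge m+c$ for every chart $\gamma$, where $c$ is the constant of Corollary~\ref{cor:local} for $Y_\gamma$. If $X$ is empty in some order, take $s_0$ to be at least that order. Suppose that $T$ has order greater than $s_0$, and that its contractions to at most $s_0$ factors belong to $X$. Then $X$ is non-empty in every order, so it contains all zero tensors. We may thus assume that $T \ne 0$.

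Let $T^+ \in \Omega_\gamma(V)$ be as in Proposition~\ref{prop:cover}. Suppose $J' \subset J(V)$ has at most $c$ elements. The pullback of $T^+$ to $\Phi(V|_{J'})$ is a restriction of a contraction of $T$ to at most $m+c$ factors. It therefore belongs to $X$, and it also belongs to $\Omega_\gamma$. Hence its truncation belongs to $Y_\gamma$. Corollary~\ref{cor:local} now gives $\pi(T^+) \in Y_\gamma$. By Proposition~\ref{prop:chart} we have $T^+ \in X$, and so $T \in X$.

It remains to bound the dimensions. For $n \le s_0$, the rule $V \mapsto X(V_1, \ldots, V_n)$, which ignores the sites, is a subvariety of $E_{[n],0}^*$ on $\cP_n$. By Corollary~\ref{cor:local}, it is cut out by the pullbacks of finitely many polynomials. Take $s \ge s_0$ to be at least the dimension of every space on which these polynomials are defined. A tensor of order $n \le s_0$ then lies in $X$ if all of its restrictions to $(\bk^s, \ldots, \bk^s)$ do.
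\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:A}]
Let $s$ be as in Theorem~\ref{thm:A}, and take generators for the ideals of $X(\bk^s, \ldots, \bk^s)$ in the orders $1, \ldots, s$. Their pullbacks define $X$. Pulling back along a linear map does not raise the degree.

Now let $X_1 \supset X_2 \supset \cdots$ be a chain of $\Delta$-varieties, and choose $s$ for the intersection $X$. For $i \gg 0$, the sets $X_i(\bk^s, \ldots, \bk^s)$ and $X(\bk^s, \ldots, \bk^s)$ agree in the orders $1, \ldots, s$. Theorem~\ref{thm:A} then gives $X_i \subset X$.
\end{proof}

For a fixed set of at most $s$ factors, the test in Theorem~\ref{thm:A} is a closed condition on the contraction vectors and the linear maps. A single general choice of them therefore suffices, and it requires at most $s^s$ values of $T$. This justifies the count of $O(n^s)$ values in the introduction.

\section{The structure theorem} \label{s:structure}

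In this section $\bk$ is algebraically closed. Cloning turns a tensor in a proper $\Delta$-variety into a linear form on a module over a polynomial ring. We prove a lemma about such linear forms in \S\ref{ss:algebra}, and deduce Theorem~\ref{thm:B} in \S\ref{ss:structure}.

\subsection{A lemma on commutative algebras} \label{ss:algebra}

Fix $d \ge 2$ and $N \ge 1$, and put $L=N^{d-1}$ and $\kappa=(d-1)NL$.

\begin{lemma} \label{lem:algebra}
Let $B$ be a commutative $\bk$-algebra. Suppose there are no $N$-dimensional subspaces $U_2, \ldots, U_d \subset B$ for which multiplication $U_2 \otimes \cdots \otimes U_d \to B$ is injective. Then $B$ has fewer than $L$ maximal ideals, each with residue field $\bk$, and their intersection $\fn$ satisfies $\fn^\kappa=0$.
\end{lemma}

\begin{proof}
For $\xi \in B$, the powers $1, \xi, \ldots, \xi^{L-1}$ are linearly dependent. Otherwise, we could take $U_g$ to be the span of the $\xi^{aN^{g-2}}$ with $0 \le a<N$. Thus $B$ is integral over $\bk$. Its residue fields all equal $\bk$, and $\fn$ is its nilradical. If it had $L$ maximal ideals, the Chinese remainder theorem would give an element with $L$ distinct values, whose first $L$ powers would be independent.

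Suppose $\xi_1 \cdots \xi_\kappa \ne 0$ with $\xi_i \in \fn$. The subalgebra generated by the $\xi_i$ is local artinian, and its associated graded ring is non-zero in degree $\kappa$. Present this graded ring as a quotient of the polynomial ring on the $\xi_i$, and choose a monomial order. There is then a standard monomial $\mu$ of degree $\kappa$. All divisors of $\mu$ are standard, so their images in $B$ are linearly independent. By the first paragraph, each exponent in $\mu$ is less than $L$. Hence $\mu$ involves at least $(d-1)N$ variables. Choose $d-1$ disjoint sets of $N$ of these variables, and let the $U_g$ be their spans. Multiplication is then injective, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}} \label{ss:structure}

Let $X$ be a proper $\Delta$-variety, and keep the notation of \S\ref{s:charts}. In particular, $X$ omits some tensor $T_0$ of order $d$ on $(\bk^N, \ldots, \bk^N)$. Let $T \in X$. A tensor of order at most $k$ lies in every $O_k(\lambda)$, so we may assume that $T$ is non-zero and has large order. Restriction carries each $O_k(\lambda)$ into another such space. By Proposition~\ref{prop:cover}, we may therefore assume that $T \in X(\Phi V) \cap \Omega_\gamma(V)$.

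\vskip .3\baselineskip
\noindent \textit{Step 1: cloning.} By Theorem~\ref{thm:offdiag}(b), the point $\pi(T) \in Y_\gamma(V)$ is clonable outside a set $M$ of at most $c$ sites, where $c$ depends only on $X$. The function $h$ is non-zero on the clones. By Proposition~\ref{prop:chart}, they lift uniquely to tensors
\[
T_n \in X(\Phi(V^{M,n})) \cap \Omega_\gamma(V^{M,n}).
\]
By uniqueness, $T_1=T$, and the $T_n$ are compatible under all injections of clones.

Let $P$ be the tensor product of the factors of $\Phi V$ indexed by $[m] \amalg M$. Let $J_0=J(V) \setminus M$, which is non-empty as $T$ has large order. Put $W=\bigoplus_{l \in J_0} V_l$ and $\Lambda=\Sym(W)$. Given $v \in P$ and vectors $w_a \in V_{l_a}$, define $f(v \otimes w_1 \cdots w_s)$ as follows. Take $n \ge s$, put the $w_a$ at distinct clones of the sites $l_a$, put $1$ at all other clones, and evaluate $T_n$. By compatibility, the result does not depend on the choices. We obtain a linear form $f$ on the $\Lambda$-module $P \otimes \Lambda$. Each $T_n$ is the pullback of $f$ along the multiplication map
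\[
P \otimes \bigotimes_{l \in J_0} (\bk \oplus V_l)^{\otimes n} \to P \otimes \Lambda .
\]

\vskip .3\baselineskip
\noindent \textit{Step 2: the annihilator of $f$.} Consider the multilinear form
\[
\Theta(z, \xi_2, \ldots, \xi_d)=f(\xi_2 \cdots \xi_d z), \qquad z \in P \otimes \Lambda, \quad \xi_g \in \Lambda .
\]
Every restriction of $\Theta$ to finite-dimensional spaces belongs to $X$. Indeed, suppose the restriction involves polynomials of degree at most $D$, with $D \ge 1$. Flatten $T_{dD}$ into $d$ groups, giving $D$ clones of each site to each group and giving $P$ to the first. The multiplication map of each group has all polynomials of degree at most $D$ in its image. The restriction is thus a minor of $T_{dD}$.

Let $B$ be the quotient of $\Lambda$ by the ideal of elements $\xi$ with $f(\xi z)=0$ for all $z$. We claim that $B$ satisfies the hypothesis of Lemma~\ref{lem:algebra}. If not, lift the offending subspaces $U_g$ to $\Lambda$. The map
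\[
P \otimes \Lambda \to (U_2 \otimes \cdots \otimes U_d)^*, \qquad z \mapsto \Theta(z, -, \ldots, -)
\]
is then surjective. Identifying each $U_g$ with $\bk^N$, we can lift the map $\bk^N \to (U_2 \otimes \cdots \otimes U_d)^*$ defined by $T_0$. This exhibits $T_0$ as a restriction of $\Theta$, contrary to $T_0 \notin X$.

\vskip .3\baselineskip
\noindent \textit{Step 3: the decomposition.} By Lemma~\ref{lem:algebra} and the Chinese remainder theorem, we can write $f=f_1+\cdots+f_r$ with $r<L$, where $f_i$ vanishes on $P \otimes \fm_i^\kappa$ and $\fm_i$ is the kernel of a homomorphism $\chi_i \colon \Lambda \to \bk$. Pulling back along multiplication, with $n=1$, gives $T=T^{(1)}+\cdots+T^{(r)}$. For $l \in J_0$, let $\lambda_{i,l}$ be the restriction of $\chi_i$ to $\bk \oplus V_l$. This linear form is non-zero, and its kernel lies in $\fm_i$. Thus $T^{(i)}$ vanishes whenever $\kappa$ of its arguments indexed by $J_0$ lie in these kernels. Choosing $\lambda_{i,l}$ arbitrarily for the other indices, we find that $T^{(i)} \in O_k(\lambda_i)$ with $k=\kappa+dN+c$. This proves the first assertion of the theorem.

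\vskip .3\baselineskip
\noindent \textit{Step 4: the converse.} A set of at most $k$ factors meets at most $k$ groups of a flattening. So a morphism of $\VecD$ pulls $O_k(\lambda)$ back into $O_k(\lambda')$, where $\lambda'$ consists of the pullbacks of the products of the $\lambda_i$ over the groups. It follows that $X_{r,k}$ is a $\Delta$-variety. Counting parameters shows that its part in $((\bk^v)^{\otimes n})^*$ has dimension at most
\[
r \big( nv+(k+1)(nv)^k \big).
\]
For $v=2$ and $n \gg 0$ this is less than $2^n$, so $X_{r,k}$ is proper. \qed

\vskip .3\baselineskip
The same count, together with the inclusion $X \subset X_{r,k}$, gives the bound on dimension stated in the introduction.

\section{An additional example} \label{s:example}

One can look for a version of Corollary~\ref{cor:A} in which $\bigotimes V_i$ is replaced with an arbitrary finitely generated $\Delta$-module. The following example shows that there is none. It is based on a known antichain of Boolean functions under identification of variables; see \cite{pippenger}.

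\begin{example}
Let $M(\{V_i\}_{i \in I})=\bigoplus_{S \subset I} \bigotimes_{i \in I} V_i$, where a morphism with surjection $f$ sends the summand $S$ to the summand $f^{-1}(S)$. This $\Delta$-module is generated by elements on at most two factors. A point of its dual is a family of tensors $(T_S)_{S \subset I}$.

For $S \subset [n]$, let $\chi_n(S)$ be $1$ if $\# S \in \{1,n-1\}$, and $0$ otherwise. For $a \ge 3$, let $X_a$ consist of the families
\[
T_S=\chi_n(f^{-1}(S)) \, T,
\]
where $n \ge a$, the map $f \colon [n] \to I$ is a surjection, and $T$ is a pure tensor. For fixed $I$, only finitely many functions $S \mapsto \chi_n(f^{-1}(S))$ arise. Thus $X_a$ is closed, and it is stable under pullback.

Take $I=[a]$ and all $V_i=\bk$. Then $\chi_a$ is a point of $X_a$. If $n>a$, a surjection $[n] \to [a]$ has a fiber whose size is between $2$ and $n-2$. Hence every point of $X_{a+1}$ vanishes on some one-element set $S$, and $\chi_a \notin X_{a+1}$. The chain $X_3 \supset X_4 \supset \cdots$ is therefore strictly descending.
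\end{example}

\section{Open problems} \label{s:problems}

\subsection{Ideals and syzygies}
Is the ideal of every $\Delta$-variety generated in bounded degree, at least in characteristic $0$? One can ask the same for each module of syzygies. Our arguments do not address these questions, since they examine one locally closed piece of the variety at a time.

\subsection{Effective bounds}
If $X$ omits a tensor of order $d \ge 2$ on $(\bk^N, \ldots, \bk^N)$, then Steps 2 and 3 of \S\ref{ss:structure} apply with this $N$, and give $r<N^{d-1}$ in Theorem~\ref{thm:B}. The integers $k$ and $s$ come from noetherian induction. It would be useful to have explicit values for them.

\subsection{Finite fields}
Tensors of a fixed order over a finite field are well-quasi-ordered by restriction \cite{bdr}. Are tensors of all orders well-quasi-ordered by minors? We used that $\bk$ is infinite in order to extract the coefficients $Q$.

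\subsection{Other ambient spaces}
The $\Delta$-module in \S\ref{s:example} needs a generator on two factors. Does the descending chain condition hold for the $\Delta$-modules $\{V_i\} \mapsto P(\bigotimes V_i)$, where $P$ is a polynomial functor? A positive answer would contain both Corollary~\ref{cor:A} and the full theorem of \cite{draisma}.

\end{document}
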